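# The Wulff construction for supercritical percolation on transitive graphs of polynomial growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider supercritical bond percolation on a vertex-transitive graph whose balls grow like $s^D$, with $D\ge 3$. The probability that a given cluster is finite and has at least $n$ vertices is known to be $\exp(-\Theta(n^{(D-1)/D}))$. We prove that the constant in the exponent exists. It is given by an anisotropic isoperimetric problem on the asymptotic cone of the graph, which is a Carnot group. Conditionally on this event, the rescaled cluster is close to a minimiser. This extends Cerf's Wulff construction from $\mathbb Z^D$ to all such graphs. The proof adapts the comparison between discrete and continuous cutsets used by Cerf and Théret for maximal flows.

## 1 First definitions and main result

Let $G$ be an infinite, connected, locally finite, vertex-transitive graph, with vertex set $V$, distance $d$, balls $B(x,s)$ and root $o$. We assume that $G$ has polynomial growth. There is then an integer $D$ such that $|B(o,s)|\asymp s^D$ for $s\ge1$ [Gr, Tr, Gu]. We suppose that $D\ge3$. A basic example is a Cayley graph of the discrete Heisenberg group, for which $D=4$.

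Each edge is open with probability $p$, independently of the others, and we fix $p_c(G)<p<1$. We write $\mathcal C$ for the open cluster of $o$ and $\theta=\mathbb P(|\mathcal C|=\infty)$. For $A\subset V$, the set $\partial A$ consists of the edges with exactly one endpoint in $A$. An edge *touches* $A$ if it has an endpoint in $A$. The constants $c,C$ may change from line to line, and depend only on $G$ and $p$ unless stated otherwise.

A cluster with $n$ vertices and density $\theta$ should have linear size
$$L=(n/\theta)^{1/D}.$$
At this scale, $G$ is close to a Carnot group $N$. In Section 2 we define dilations $\delta_t$ of $N$, a lattice $\Gamma$ of translations, and for each $A\subset V$ a set $\widehat A\subset N$ of volume $|A|$. We also define a surface tension $\tau$ and the associated surface energy $I$. Let
$$w=\inf\{I(F): F\subset N\text{ has finite perimeter and }|F|=1\},$$
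and let $\mathcal M$ be the set of minimisers. Since the cluster is porous, we thicken it before comparing it with $\mathcal M$. We set $b=L^{1/(2D)}$ and
$$\mathcal C^+=\{x:d(x,\mathcal C)\le b\},\qquad 
\Delta_n=\inf_{\gamma\in\Gamma,\ F\in\mathcal M}\big|\delta_{1/L}(\gamma\,\widehat{\mathcal C^+})\,\triangle\, F\big|.$$

**Theorem 1.** *The surface tension $\tau$ extends to a norm on the horizontal layer of $N$, the constant $w$ is positive and finite, and*
$$\lim_{n\to\infty}\frac{\log\mathbb P(n\le|\mathcal C|<\infty)}{n^{(D-1)/D}}=-\frac{w}{\theta^{(D-1)/D}}.$$
*Moreover $\mathcal M$ is not empty, and for each $\varepsilon>0$ there is $c(\varepsilon)>0$ such that, for large $n$,*
$$\mathbb P\big(\Delta_n\ge\varepsilon\ \big|\ n\le|\mathcal C|<\infty\big)\le\exp\big(-c(\varepsilon)\,n^{(D-1)/D}\big).$$

**Remark.** When $N$ is abelian, $\mathcal M$ consists of the translates of the Wulff crystal of $\tau$. We do not identify $\mathcal M$ in general: in the Heisenberg group this is an anisotropic form of Pansu's isoperimetric problem. We do not treat $D=2$. Every graph whose cone is not abelian has $D\ge4$.

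## 2 Computation of $w$

### 2.1 Geometric notations

By Trofimov's theorem [Tr], $V$ has an invariant partition into finite blocks, on which $\mathrm{Aut}(G)$ induces a finitely generated virtually nilpotent group with finite stabilisers. Let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in this group. It acts freely on the blocks, with finitely many orbits. Choosing a block in each orbit gives a quasi-isometry $\pi:V\to\Gamma$ whose fibres all have the same size $f$. Each $\gamma\in\Gamma$ has a lift $\tilde\gamma\in\mathrm{Aut}(G)$ with $\pi(\tilde\gamma x)=\gamma\pi(x)$.

The group $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group $N$, which we identify with its Lie algebra. The following facts are classical [Gu, Pa, Br]. Write $N=\mathfrak m_1\oplus\dots\oplus\mathfrak m_k$, where $\mathfrak m_i$ complements the $(i+1)$-th term of the lower central series in the $i$-th. Fix a Euclidean structure making these spaces orthogonal. For $z=(z^1,\dots,z^k)$ put
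$$\delta_tz=(tz^1,\dots,t^kz^k),\qquad \|z\|=\max_i|z^i|^{1/i}.$$
Then $D=\sum_i i\dim\mathfrak m_i$, and
$$d(x,y)+1\asymp\|\pi(x)^{-1}\pi(y)\|+1.$$
Each $g\in N$ is a product of at most $C(1+\|g\|)$ elements of a fixed compact set. The product is triangular:
$$(yz)^i=y^i+z^i+P_i(y,z),\tag{1}$$
where $P_1=0$ and $P_i$ is a polynomial in the components of index less than $i$.

As $L\to\infty$, the products $y\cdot_Lz=\delta_{1/L}(\delta_Ly\,\delta_Lz)$ converge, locally uniformly with all derivatives, to a product $y*z$. The group $(N,*)$ is a Carnot group with horizontal layer $\mathfrak m_1$. Lebesgue measure, denoted $|\cdot|$, is bi-invariant for all these products.

Let $\Phi$ be a bounded Borel fundamental domain for the left action of $\Gamma$. We scale the Euclidean structure so that $|\Phi|=f$. We cut each $\gamma\Phi$ into cells $\Phi_x$, $x\in\pi^{-1}(\gamma)$, of volume one, and we set
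$$\widehat A=\bigcup_{x\in A}\Phi_x,\qquad \pi_L=\delta_{1/L}\circ\pi,\qquad U_L=\pi_L^{-1}(U)\quad(U\subset N).$$
On bounded subsets of $N$, the map $\pi_L$ moves by $O(1/L)$ along an edge, and $\delta_{1/L}\Phi_x$ lies within $O(1/L)$ of $\pi_L(x)$. Hence $L^{-D}\sum_x\varphi(\pi_Lx)\to\int\varphi$ for every compactly supported Riemann integrable $\varphi$.

The horizontal gradient is defined by $\nabla v(z)\cdot e=\frac{d}{dt}v(z*te)|_{t=0}$ for $e\in\mathfrak m_1$. A *vertical half-space* is a set $H=\{z:\nu\cdot z^1<a\}$, where the normal $\nu$ is a unit vector of $\mathfrak m_1$. We write $\sigma_H$ for Lebesgue measure on the hyperplane $\partial H$, and $H_\nu$ for the half-space with $a=0$.

### 2.2 Counting edges

**Lemma 1.**

(i) *Let $H=\{\nu\cdot z^1<a\}$, let $a_L\to a$ and let $K$ be compact. At most $(C\sigma_H(K)+o(1))L^{D-1}$ edges of $\partial\{x:\nu\cdot\pi_L(x)^1<a_L\}$ touch $K_L$.*

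(ii) *If $v$ is smooth with compact support, then uniformly over the edges $xy$,*
$$|v(\pi_Lx)-v(\pi_Ly)|\le\big(C|\nabla v(\pi_Lx)|+o(1)\big)/L.$$

(iii) *For $A\subset V$ finite, $g\in N$ and $s\ge1$,*
$$|\widehat A\,\triangle\,\widehat Ag|\le C(1+\|g\|)\,|\partial A|,\tag{2}$$
$$\#\{(x,y):x\in A,\ y\notin A,\ d(x,y)\le s\}\le Cs^{D+1}|\partial A|.\tag{3}$$

*Proof.* (i) By (1), the rescaled cells of the endpoints of these edges lie in a slab of width $C/L$ around $\{\nu\cdot z^1=a_L\}$. They lie within $o(1)$ of $K$, and each has volume $L^{-D}$. It remains to compare volumes.

(ii) The element $g=\pi(x)^{-1}\pi(y)$ takes finitely many values, and $\delta_{1/L}g=g^1/L+O(L^{-2})$. Thus $\pi_Ly=\pi_Lx*(g^1/L)+o(1/L)$.

(iii) If $g$ is in a fixed compact set, each cell meeting $\widehat A\triangle\widehat Ag$ belongs to a vertex within bounded distance of $\partial A$. This gives (2) for such $g$, and the triangle inequality gives the general case. The left side of (3) is at most $\int_{\|g\|\le Cs}|\widehat A\triangle\widehat Ag|\,dg$. ∎

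Taking in (3) a radius $s\asymp|A|^{1/D}$ with $|B(o,s)|\ge2|A|$, we recover the isoperimetric inequality
$$|A|\le C|\partial A|^{D/(D-1)}.\tag{4}$$

### 2.3 Definition of $\tau$

For each unit $\nu\in\mathfrak m_1$, choose an orthonormal basis of $N$ which starts with $\nu$ and is made of bases of the $\mathfrak m_i$. Let $Q_\nu$ be the open unit cube centred at $0$ in this basis. We make the choice Borel in $\nu$, with $Q_{-\nu}=Q_\nu$.

When $\nu$ is fixed and $\ell$ is an integer, we write
$$Q_\ell=(Q_\nu)_\ell,\qquad \mathsf H^t=\{x:\nu\cdot\pi(x)^1<t\}.$$
For $\rho>0$, let $\mathcal A_\ell(\nu,\rho)$ be the event that there is $S\subset Q_\ell$ such that no open edge joins $S$ to $Q_\ell\setminus S$, and
$$|S\,\triangle\,(\mathsf H^0\cap Q_\ell)|\le\rho\,\ell^D.$$
This event depends only on the edges inside $Q_\ell$. The surface tension is the monotone limit
$$\tau(\nu)=\lim_{\rho\downarrow0}\ \liminf_{\ell\to\infty}\ -\ell^{1-D}\log\mathbb P(\mathcal A_\ell(\nu,\rho)).$$
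It is a Borel function. Closing the edges of $\partial\mathsf H^0$ and using Lemma 1(i), we see that $0\le\tau\le C$.

### 2.4 The continuous isoperimetric problem

A set $F\subset N$ has *finite perimeter* if $\nabla1_F$ is a finite vector measure. We then write $\nabla1_F=-\nu_F\,\mu_F$, with $\mu_F\ge0$ and $|\nu_F|=1$, and we set
$$I(F)=\int\tau(\nu_F)\,d\mu_F.$$
For a vertical half-space $H$ with normal $\nu$, we have $\nabla 1_H=-\nu\,\sigma_H$. The perimeter measure is invariant under left $*$-translations, and it is homogeneous of degree $D-1$ under dilations. Hence
$$I(F)\ge w\,|F|^{(D-1)/D}\quad\text{whenever }|F|<\infty.\tag{5}$$
A cube has finite perimeter, so $w<\infty$.

## 3 State of the art

### 3.1 Existing estimates for finite clusters

On $\mathbb Z^D$, the exponent $(D-1)/D$ comes from the lower bound of Aizenman, Delyon and Souillard [ADS] and the upper bound of Kesten and Zhang [KZ], completed by Grimmett and Marstrand [GM]. The constant and the shape were found by Alexander, Chayes and Chayes [ACC] for $D=2$, and by Cerf [Ce1, Ce2] for $D\ge3$.

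For general graphs of polynomial growth, the order of the decay is due to Contreras, Martineau and Tassion [CMT]. We use two of their results. Call a vertex $x$ *$s$-good* if the following two conditions hold, and *$s$-bad* otherwise:

- an open path joins $B(x,s/2)$ to $V\setminus B(x,3s)$;
- any two vertices of $B(x,s)$ that are joined to $V\setminus B(x,3s)$ are joined to each other inside $B(x,3s)$.

**Theorem 2** (Contreras, Martineau and Tassion). *For $p>p_c$:*

(a) $\mathbb P(n\le|\mathcal C|<\infty)\le\exp(-cn^{(D-1)/D})$ *for all $n\ge1$;*

(b) $\mathbb P(o\text{ is }s\text{-good})\to1$ *as $s\to\infty$.*

Diskin, Easo, Radhakrishnan, Sudakov and Tassion [DERST] have since extended (a) to all transitive graphs, with the isoperimetric function in the exponent. These results leave the constant undetermined. To our knowledge, the existence of the limit in Theorem 1 was not known for any graph with a non-abelian cone. For distances, as opposed to surfaces, random limit theorems on nilpotent groups go back to Benjamini and Tessera [BT].

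### 3.2 Blow-ups in Carnot groups

Part (a) of the next theorem is due to Ambrosio [Am]. Part (b) is the main result of Ambrosio, Kleiner and Le Donne [AKL], building on [FSS].

**Theorem 3.** *Let $F$ have finite perimeter in $(N,*)$, and let $\varphi$ be a bounded Borel function. For $\mu_F$-almost every $z$:*

(a) *for all small $r$, we have $cr^{D-1}\le\mu_F(z*\{\|\cdot\|\le r\})\le Cr^{D-1}$, and $z$ is a Lebesgue point of $\nu_F$ and of $\varphi$ with respect to $\mu_F$;*

(b) *along some sequence $r\to0$, the sets $\delta_{1/r}(z^{-1}*F)$ converge to $H_{\nu_F(z)}$ in $L^1_{\rm loc}$.*

### 3.3 Discrete and continuous cutsets

Cerf and Théret [CT] prove that the maximal flow through a domain of $\mathbb R^d$ converges to the value of a continuous min-cut problem. Their scheme, which has its roots in [Ce1, Ce2], has two halves.

In the first, compactness brings a discrete cutset close to a set of finite perimeter, and a Vitali covering reduces its cost to flat problems in small cells. In the second, a set of finite perimeter is replaced by one that is flat except on a small area, and good cuts of flat cells are glued along it. We follow this scheme, with the cost of closing a cut in the role of its capacity.

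Three ingredients have to be replaced.

1. In place of De Giorgi's structure theorem we have only Theorem 3(b), which gives flatness along some scales. This suffices for a Vitali covering.
2. When $N$ is not abelian, vertical half-spaces cannot enclose a bounded set, so there is no polyhedral approximation by them. We close the surface by a coarea argument on the graph.
3. The lattice need not admit dilations. We compare scales by tiling vertical slabs with the help of (1).

The lower bound is proved in Section 4, the upper bound and the shape in Section 5, and the norm property in Section 6.

## 4 Flat approximation: the lower bound

**Theorem 4.** *If $F$ has finite perimeter and $1<|F|<\infty$, then*
$$\liminf_{n\to\infty}L^{1-D}\log\mathbb P(n\le|\mathcal C|<\infty)\ge-I(F).$$

By slightly dilating sets of volume one, we deduce that
$$\liminf_{n\to\infty}L^{1-D}\log\mathbb P(n\le|\mathcal C|<\infty)\ge-w.\tag{6}$$
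Together with Theorem 2(a), this shows that $w>0$.

**Sketch of the proof.** We cover most of the boundary of $F$ by boxes in which $F$ is nearly a half-space. We build a set of vertices which is exactly a half-space in a slightly smaller copy of each box, and has few boundary edges elsewhere. We pay $\tau$ for the flat pieces and close the other boundary edges one by one. The clusters trapped inside are then joined to $o$ at negligible cost.

### 4.1 Preparation of the proof

**Covering by boxes.** Given $z_i,r_i,\nu_i$ and $\eta\in(0,1/2)$, we write
$$U_i=z_i*\delta_{r_i}Q_{\nu_i},\qquad U_i^-=z_i*\delta_{(1-\eta)r_i}Q_{\nu_i},\qquad H_i=z_i*H_{\nu_i}.$$

**Lemma 2.** *Let $F$ have finite perimeter, let $\eta\in(0,1/2)$ and $\varepsilon\in(0,1)$, and let $\rho(\cdot)$ be any positive function of the direction. There are finitely many boxes $U_i$, with disjoint closures and $r_i\le1$, such that:*

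(a) $|(F\triangle H_i)\cap U_i|\le\rho(\nu_i)\,r_i^D$ *for each $i$;*

(b) $\sum_ir_i^{D-1}\le2\mu_F(N)$;

(c) $\big|I(F)-\sum_i\tau(\nu_i)r_i^{D-1}\big|\le\varepsilon$;

(d) $\mu_F\big(N\setminus\bigcup_iU_i^-\big)\le2D\eta\,\mu_F(N)+\varepsilon$.

*Proof.* Let $z$ be as in Theorem 3 for $\varphi=\tau(\nu_F)$, and put $\nu=\nu_F(z)$. Consider the blow-ups $F_r$ along the sequence given by Theorem 3(b). Their perimeter measures are locally bounded, and $\nabla1_{F_r}\to\nabla1_{H_\nu}$ weakly. Since $z$ is a Lebesgue point, $\nabla1_{F_r}+\nu\mu_{F_r}\to0$ in total variation on compact sets. Thus $\mu_{F_r}\to\sigma_{H_\nu}$ weakly.

Fix $\varepsilon'\in(0,1/2)$. It follows that there are arbitrarily small $r$ for which the box $U=z*\delta_rQ_\nu$ satisfies (a), and the numbers
$$r^{1-D}\mu_F(\overline U),\qquad r^{1-D}\mu_F(U^-),\qquad r^{1-D}\int_{\overline U}\tau(\nu_F)\,d\mu_F$$
are within $\varepsilon'$ of $1$, $(1-\eta)^{D-1}$ and $\tau(\nu)$ respectively.

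Vitali's covering argument selects a disjoint sequence of these closed boxes, with the following property. For each $j$, the points $z$ not covered by the first $j$ boxes lie in $\bigcup_{i>j}z_i*\{\|\cdot\|\le Cr_i\}$. We admit only radii $r$ so small that Theorem 3(a) applies at $Cr$. Disjointness gives (b), so the measure of this union tends to $0$ as $j\to\infty$. Taking $\varepsilon'$ small and $j$ large gives (c) and (d). ∎

**Pinning a cut.** For $W\subset V$ finite and $A\subset V$, let $\mathrm{Sep}(W,A)$ be the event that there is a set $S$ with $S\setminus W=A\setminus W$ such that all edges of $\partial S$ touching $W$ are closed. This event is decreasing and depends only on the edges touching $W$.

If the sets $W_j$ are at mutual distances at least $2$, their witnesses can be patched together, and
$$\mathrm{Sep}\Big(\bigcup_jW_j,A\Big)=\bigcap_j\mathrm{Sep}(W_j,A).\tag{7}$$
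The next lemma is a version of Cerf's interface lemma [Ce2].

**Lemma 3.** *Given $\nu$, $t_0$ and $\varepsilon>0$, there are arbitrarily large $\ell$ such that, for all $|t|\le t_0$,*
$$\mathbb P(\mathrm{Sep}(Q_\ell,\mathsf H^t))\ge\exp\big(-(\tau(\nu)+\varepsilon)\ell^{D-1}\big).$$

*Proof.* Let $\eta,\rho$ be small. By the definition of $\tau$, there are arbitrarily large $\ell$ with
$$\mathbb P(\mathcal A_\ell(\nu,\rho))\ge\exp\big(-(\tau(\nu)+\varepsilon/2)\ell^{D-1}\big).$$
Suppose that this event occurs, with witness $S$. For large $\ell$, the set $X=S\triangle(\mathsf H^t\cap Q_\ell)$ has at most $2\rho\ell^D$ vertices.

For $1\le j\le\eta\ell$ put $W_j=\{x:d(x,V\setminus Q_\ell)>j\}$. The edge sets $\partial W_j$ are disjoint and lie inside $Q_\ell$. Put $R=C\ell^{D-1}/\eta$. For some $j$ we have $|\partial W_j|\le R$, and the set $Y$ of edges of $\partial W_j$ touching $X$ satisfies $|Y|\le\rho R$.

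Let $Y_0$ be the deterministic set of edges of $\partial\mathsf H^t$ touching $Q_\ell\setminus W_{\lfloor\eta\ell\rfloor}$. The image of $Q_\ell\setminus W_{\lfloor\eta\ell\rfloor}$ under $\pi_\ell$ lies within $C\eta$ of the boundary of $Q_\nu$. So Lemma 1(i) gives $|Y_0|\le C\eta\ell^{D-1}$.

Put $S'=(S\cap W_j)\cup(\mathsf H^t\setminus W_j)$. An edge of $\partial S'$ touching $Q_\ell$ either belongs to $Y\cup Y_0$, or joins $S$ to $Q_\ell\setminus S$ and is closed. Thus closing $Y\cup Y_0$ produces a configuration in $\mathrm{Sep}(Q_\ell,\mathsf H^t)$.

There are at most $\ell e^{h(\rho)R}$ possible sets $Y$, where $h$ is the binary entropy function. Summing over them, we obtain
$$\mathbb P(\mathcal A_\ell(\nu,\rho))\le\ell\,e^{h(\rho)R}\,(1-p)^{-\rho R-C\eta\ell^{D-1}}\ \mathbb P(\mathrm{Sep}(Q_\ell,\mathsf H^t)).$$
We choose $\eta$ small, and then $\rho$ small. ∎

**Closing a flat piece.** Lemma 3 concerns only some scales. Tiling extends it to all large scales.

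**Lemma 4.** *Let $H$ be a vertical half-space with normal $\nu$, let $K$ be compact and let $\varepsilon>0$. Let $Z_L$ be the set of edges of $\partial H_L$ touching $K_L$. For all large $L$ there is a set $W$, contained in a neighbourhood of $Z_L$ whose radius does not depend on $L$, such that*
$$\mathbb P\big(\mathrm{Sep}(W,H_L),\text{ and the edges of }Z_L\text{ not touching }W\text{ are closed}\big)\ge e^{-(\tau(\nu)\sigma_H(K)+\varepsilon)L^{D-1}}.$$

*Proof.* Write $H=\{\nu\cdot z^1<a\}$ and let $\eta$ be small. Take a large $\ell$ given by Lemma 3, with error $\eta$ and $t_0=\sup_{\phi\in\Phi}|\phi^1|$. Put $\ell'=(1+\eta)\ell$.

We use the basis attached to $\nu$, and denote by $Q'$ the half-open version of $Q_\nu$. Let $z$ range over the points whose first coordinate is $La$ and whose other coordinates in $\mathfrak m_i$ belong to $(\ell')^i\mathbb Z$. Solving (1) layer by layer shows that the tiles $T_z=z\,\delta_{\ell'}Q'$ partition the slab
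$$\{y:-\ell'/2\le\nu\cdot y^1-La<\ell'/2\}.$$

Keep the tiles that contain the image under $\pi$ of an endpoint of an edge of $Z_L$. They cover all these images. Each has volume $(\ell')^D$, and after rescaling they lie within $o(1)$ of $K$. Their number is therefore at most $(\sigma_H(K)+o(1))(L/\ell')^{D-1}$.

For each such tile, write $z=\gamma_z\phi$ with $\gamma_z\in\Gamma$ and $\phi\in\Phi$, and put $W_z=\tilde\gamma_zQ_\ell$. Then $\tilde\gamma_z^{-1}H_L=\mathsf H^t$ with $t=\nu\cdot\phi^1$. Since $\delta_{1/\ell}\phi\to0$ uniformly, we have for large $\ell$
$$\delta_{1+\eta/2}Q_\nu\ \subset\ \delta_{1/\ell}(\gamma_z^{-1}T_z)\ \subset\ \delta_{1+2\eta}Q_\nu.$$
By the first inclusion, $W_z$ and its neighbours lie in $\pi^{-1}(T_z)$. So the sets $W_z$ are at mutual distances at least $2$. By the second inclusion and Lemma 1(i), at most $C\eta\ell^{D-1}$ edges of $\partial H_L$ touch $\pi^{-1}(T_z)$ without touching $W_z$.

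Take $W=\bigcup_zW_z$. By (7), independence and Lemma 3, each tile contributes a factor at least $\exp(-(\tau(\nu)+C\eta)\ell^{D-1})$ to the probability. It remains to take $\eta$ small. ∎

### 4.2 The main argument

Constants written $C_F$ may depend on $F$.

**First step: a deterministic set of vertices.** Apply Lemma 2 with a small $\eta$, with $\varepsilon=\eta$ and $\rho\equiv\eta^2$. Choose smooth functions $0\le\chi_i\le1$, supported in $U_i$ and equal to $1$ near $\overline{U_i^-}$, with $|\nabla\chi_i|\le C/(\eta r_i)$.

Convolution on the left commutes with $\nabla$. By convolving $1_F$ and cutting off far away, we find a smooth compactly supported function $0\le v\le1$ such that $\|v-1_F\|_1\le\eta$ and
$$\int_{U_i}|v-1_{H_i}|\le2\eta^2r_i^D,\qquad\int_{N\setminus\bigcup U_i^-}|\nabla v|\le C_F\eta.$$
These inequalities follow from (a) and (d). Define
$$u=\Big(1-\sum_i\chi_i\Big)v+\sum_i\chi_i1_{H_i}.$$
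Then $\|u-1_F\|_1\le C_F\eta$. For any points $y,y'$ of $N$,
$$|u(y)-u(y')|\le|v(y)-v(y')|+\sum_i|\chi_i(y)-\chi_i(y')|\,|1_{H_i}-v|(y)+\sum_i\chi_i(y')\,|1_{H_i}(y)-1_{H_i}(y')|.$$

Call an edge *residual* if it touches none of the sets $(\overline{U_i^-})_L$. We sum the last inequality over the images under $\pi_L$ of the residual edges. We use Lemma 1(ii) for the first two terms and Lemma 1(i) for the third. For large $L$, the sum is at most
$$CL^{D-1}\Big(C_F\eta+\sum_i\frac{2\eta^2r_i^D}{\eta r_i}+\sum_i\eta r_i^{D-1}\Big)\le C_F\,\eta L^{D-1}.$$
By the discrete coarea formula, there is $t\in(1/4,3/4)$ such that the finite set
$$A=\{x:u(\pi_Lx)>t\}$$
has at most $C_F\eta L^{D-1}$ residual boundary edges. This set coincides with $(H_i)_L$ on the preimage of a fixed neighbourhood of $\overline{U_i^-}$.

**Second step: closing its boundary.** Apply Lemma 4 to each pair $(H_i,\overline{U_i^-})$, with errors summing to $\eta$. Let $W$ be the union of the sets obtained. Let $\mathcal S$ be the event that all the events of Lemma 4 occur and that all residual edges of $\partial A$ are closed. By Harris' inequality and (c),
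$$\mathbb P(\mathcal S)\ge\exp\big(-(I(F)+C_F\eta)L^{D-1}\big).$$
On $\mathcal S$, (7) gives a set $S$ with $S\triangle A\subset W$ whose boundary is entirely closed. In particular, every vertex of $A\setminus W$ has a finite cluster.

**Third step: filling the inside.** The set $\Omega=\{u>3/4\}\setminus\bigcup_i\partial H_i$ is open, and $|\Omega|\ge|F|-4\|u-1_F\|_1>1$ for small $\eta$. Choose a finite union of closed cubes $K\subset\Omega$ with $|K|>1$. Fix $a>0$ so small that $\pi_L$ maps the $5aL$-neighbourhood of $K_L$ into a fixed compact subset of $\Omega$. For large $L$, this neighbourhood lies in $A\setminus W$, and $\mathcal S$ does not depend on the edges inside it.

Let $X$ be the number of $x\in K_L$ joined to $V\setminus B(x,4aL)$. We have $X\le|K_L|$ and
$$\mathbb EX\ge\theta|K_L|=(|K|+o(1))\,n.$$
Hence $\mathbb P(X\ge n)$ is bounded away from $0$. Cover $K_L$ by $J$ balls of radius $aL$ centred in $K_L$, with $J$ independent of $L$. By Theorem 2(b), all the centres are $aL$-good with probability tending to $1$. In that case the vertices counted by $X$ belong to at most $J$ clusters.

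These events are independent of $\mathcal S$. Thus, with probability at least a constant times $\mathbb P(\mathcal S)$, there are at most $J$ finite clusters meeting $K_L$ whose total size is at least $n$.

Join $o$ to each of these clusters by a geodesic of length $O(L)$. Open the edges of the geodesics. Close every edge leading from a geodesic to a vertex that lies neither on the geodesics nor in the clusters. In the new configuration, $n\le|\mathcal C|<\infty$.

We have changed $O(L)$ edges in a ball of radius $O(L)$, so the loss in probability is at most a factor $e^{O(L\log L)}$. Since $D\ge3$, this factor is $e^{o(L^{D-1})}$. Letting $\eta\to0$ proves Theorem 4. ∎

## 5 Compactness: the upper bound and the shape

For $A\subset V$ finite and $m\ge0$, let $\mathrm{Iso}(A,m)$ be the event that some set $S$ with closed boundary satisfies $|S\triangle A|\le m$. We first reduce the problem to events of this kind, and then bound their probability.

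### 5.1 Coarse graining

The next lemma follows the Euclidean arguments of [KZ, Ce2]. We need two facts about $G$. It has one end, and its cycle space is generated by cycles of bounded length. Both hold because $G$ is quasi-isometric to a finitely generated nilpotent group with $D\ge2$. By [BB, Ti], there is therefore a constant $t_G$ with the following property: if $X$ and $V\setminus X$ are connected, any two edges of $\partial X$ are linked by a chain of edges of $\partial X$ with gaps at most $t_G$.

**Lemma 5.** *For each $\Lambda>0$ there are $M<\infty$ and $m_L=o(L^D)$ such that the following holds for large $n$, outside an event of probability at most $e^{-\Lambda L^{D-1}}$. If $n\le|\mathcal C|<\infty$, there is a set $A$ with $\mathcal C\subset A\subset\mathcal C^+\subset B(o,2L^{D+1})$ such that*
$$|\partial A|\le ML^{D-1},\qquad|A|\ge L^D-m_L,\qquad|\mathcal C^+\setminus A|\le m_L,$$
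*and $\mathrm{Iso}(A,m_L)$ occurs.*

*Proof.* By Theorem 2(a), we may assume that $|\mathcal C|\le L^{D+1}$.

**First step: bad blocks.** Fix a large integer $j\ge t_G$, and a maximal set $Y\subset V$ whose points are at mutual distances greater than $j$. Declare two points of $Y$ adjacent if their distance is at most $70j$. The degree of this graph is bounded independently of $j$. The events that pairwise non-adjacent points are $11j$-bad are independent. So $i$ given points of $Y$ are all $11j$-bad with probability at most $q_j^{\,i}$, where $q_j\to0$ by Theorem 2(b).

Let $\mathcal B$ be the union of those connected components of the set of $11j$-bad points of $Y\cap B(o,2L^{D+1})$ that have at least $\log L$ points. If $|\mathcal B|=i$, there are at most $i/\log L$ components, and the root of each can be chosen in $e^{C\log L}$ ways. So there are at most $C^i$ possible sets $\mathcal B$ of size $i$, with $C$ independent of $j$. For $j$ large enough,
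$$\mathbb P(|\mathcal B|\ge i)\le2e^{-i}.$$
We may therefore assume that $|\mathcal B|\le(\Lambda+1)L^{D-1}$.

**Second step: filling small holes.** Let $A_0=\{x:d(x,\mathcal C)\le10j\}$. For each component $X$ of $V\setminus A_0$, let $Y(X)$ be the set of points of $Y$ within distance $j$ of an endpoint in $A_0$ of an edge of $\partial X$. Both $X$ and its complement are connected, so $Y(X)$ is connected in the graph on $Y$.

Each $y\in Y(X)$ satisfies $9j\le d(y,\mathcal C)\le11j$, and $\mathcal C$ is not contained in $B(y,33j)$. If $y$ were $11j$-good, then $\mathcal C$ would meet $B(y,11j/2)$. So $y$ is $11j$-bad.

Call $X$ *small* if $|Y(X)|<\log L$. In that case $|\partial X|=O(\log L)$. The infinite component is not small, by (4) applied to its complement, which is finite and contains $\mathcal C$. By (4) again, small components have $O((\log L)^{3/2})$ vertices.

Let $A$ be the union of $A_0$ and the small components. Then $A\subset\mathcal C^+$. Every edge of $\partial A$ is within distance $j$ of $\mathcal B$, so $|\partial A|\le ML^{D-1}$. Finally, the $3b$-neighbourhood of $\partial A$ has $O(b^DL^{D-1})=O(L^{D-1/2})$ vertices, and it contains $\mathcal C^+\setminus A$.

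**Third step: densities.** Call $x$ *long* if it is joined to $V\setminus B(x,3b)$. The probability that $x$ is long tends to $\theta$, and the probability that it is $b$-bad tends to $0$.

Fix a deterministic set $A'\subset B(o,2L^{D+1})$ with $|\partial A'|\le ML^{D-1}$. By (4), $|A'|=O(L^D)$. We can split $V$ into $O(b^D)=O(L^{1/2})$ classes, within each of which the above events at distinct vertices are independent. By Hoeffding's inequality in the form of [Ja], the number of long vertices of $A'$ exceeds its mean by $L^{D-1/8}$ with probability at most $\exp(-c(M)L^{D-3/4})$. The same bound holds for $b$-bad vertices.

A finite set is determined by its boundary, so there are only $\exp(O(L^{D-1}\log L))$ sets $A'$. We may thus assume that $A$ has at most $\theta|A|+o(L^D)$ long vertices and $o(L^D)$ vertices that are $b$-bad.

All vertices of $\mathcal C$ are long, and $|\mathcal C|\ge\theta L^D$. Hence $|A|\ge L^D-o(L^D)$.

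Let $S$ be the union of $\mathcal C$ and the clusters of the vertices of $A$ that are not long. Its boundary is closed, and $S\setminus A$ lies in the $3b$-neighbourhood of $\partial A$. A vertex $x\in A\setminus S$ is long, is not in $\mathcal C$, and satisfies $d(x,\mathcal C)\le b$. It is therefore $b$-bad. Thus $|S\triangle A|=o(L^D)$. ∎

### 5.2 Limits of sets with bounded boundary

The set $A$ may split into pieces that are far apart. We handle this by concentration-compactness, as Leonardi and Rigot [LR] do for the continuous problem.

**Lemma 6.** *Suppose that, along a sequence $L\to\infty$, finite sets $A_L$ satisfy $|\partial A_L|\le ML^{D-1}$ and $L^{-D}|A_L|\to v>0$. Along a subsequence, there are countably many sequences $\gamma_L^j\in\Gamma$ and sets $F_j$ of finite perimeter such that*
$$\delta_{1/L}\big((\gamma_L^j)^{-1}\widehat{A_L}\big)\to F_j\ \text{ in }L^1_{\rm loc},\qquad\sum_j|F_j|=v,$$
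*and $L^{-1}\|(\gamma_L^j)^{-1}\gamma_L^{j'}\|\to\infty$ for $j\ne j'$.*

*Proof.* Let $\gamma_L$ be any sequence in $\Gamma$, and let $u_L$ be the indicator of $\delta_{1/L}(\gamma_L^{-1}\widehat{A_L})$. By (2),
$$\int|u_L(z\cdot_Lg)-u_L(z)|\,dz\le CM(\|g\|+1/L).\tag{8}$$
Let $\varphi$ be a smooth probability density supported in $\{\|g\|\le\varepsilon\}$. The functions
$$z\mapsto\int u_L(y)\,\varphi(z^{-1}\cdot_Ly)\,dy$$
are equicontinuous on compact sets. By (8), they are within $CM(\varepsilon+1/L)$ of $u_L$ in $L^1$. So a subsequence of $u_L$ converges in $L^1_{\rm loc}$ to an indicator $1_F$. Passing to the limit in (8) gives
$$\int|1_F(z*g)-1_F(z)|\,dz\le CM\|g\|.$$
Taking $g\in\mathfrak m_1$ shows that $F$ has finite perimeter.

Now let $s=L/i$, with $i\ge1$ fixed. Call $x\in A_L$ *dense* if $A_L$ contains at least half of $B(x,s)$. By (3), at most $CML^D/i$ vertices of $A_L$ are not dense. A maximal family of dense vertices at mutual distances greater than $2s$ has a cardinality bounded independently of $L$.

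Doing this for every $i$, we obtain countably many sequences of vertices $x_L^j$ with the following property. For each $\varepsilon>0$, a fixed finite number of the balls $B(x_L^j,2L)$ contain all but $\varepsilon L^D$ vertices of $A_L$.

Extract a subsequence along which all the ratios $d(x_L^j,x_L^{j'})/L$ converge in $[0,\infty]$. Keep one index in each class of indices for which these limits are finite, and set $\gamma_L^j=\pi(x_L^j)$. A diagonal extraction gives the sets $F_j$. The covering property gives $\sum_j|F_j|\ge v$. The divergence of the centres gives the reverse inequality. ∎

**Lemma 7.** *Along the subsequence of Lemma 6, if $m_L=o(L^D)$, then*
$$\limsup L^{1-D}\log\mathbb P(\mathrm{Iso}(A_L,m_L))\le-\sum_jI(F_j).$$

*Proof.* Fix finitely many indices $j$, and small $\varepsilon,\eta$. For each direction $\nu$, choose $\rho(\nu)>0$ such that
$$\liminf_{\ell\to\infty}-\ell^{1-D}\log\mathbb P\big(\mathcal A_\ell(\nu,2^{D+1}\rho(\nu))\big)\ge\tau(\nu)-\varepsilon.$$
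Apply Lemma 2 to each $F_j$ with this function.

Consider a box $U_i$ of $F_j$. Choose $\gamma_{L,i}\in\Gamma$ with $\delta_{1/L}\gamma_{L,i}\to z_i$. Put
$$\ell=\lfloor(1-\eta)r_iL\rfloor,\qquad g=\gamma_L^j\gamma_{L,i},\qquad W=\tilde gQ_\ell,$$
where $Q_\ell$ and $\mathsf H^0$ refer to the direction $\nu_i$. Under the map $z\mapsto\delta_{1/L}((\gamma_L^j)^{-1}z)$, the image of $\widehat W$ lies in $U_i$ for large $L$, and converges to $U_i^-$. The image of $\widehat{W\cap\tilde g\mathsf H^0}$ converges to $U_i^-\cap H_i$. Therefore
$$L^{-D}\big|(A_L\triangle\tilde g\mathsf H^0)\cap W\big|\ \longrightarrow\ |(F_j\triangle H_i)\cap U_i^-|\le\rho(\nu_i)r_i^D.$$

If $S$ witnesses $\mathrm{Iso}(A_L,m_L)$ and $L$ is large, then $S\cap W$ witnesses the image under $\tilde g$ of the event $\mathcal A_\ell(\nu_i,2^{D+1}\rho(\nu_i))$. The sets $W$ attached to the different boxes of the different $F_j$ are disjoint. These events are thus independent, and the limit superior is at most
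$$-(1-\eta)^{D-1}\sum_j\sum_i(\tau(\nu_i)-\varepsilon)\,r_i^{D-1}.$$
We use (b) and (c) of Lemma 2, let $\varepsilon$ and $\eta$ tend to $0$, and then include more and more indices $j$. ∎

### 5.3 Proof of the limit and of the shape

Let $\mathcal G_n\subset\{n\le|\mathcal C|<\infty\}$ be any events. Suppose that, along a subsequence,
$$L^{1-D}\log\mathbb P(\mathcal G_n)\to-w'\quad\text{with }w'\le w.\tag{9}$$
We claim that $w'=w$, that $\mathcal M\ne\varnothing$, and that along a further subsequence there are configurations $\omega_n\in\mathcal G_n$ with $\Delta_n(\omega_n)\to0$.

Apply Lemma 5 with $\Lambda=w+1$, and remove the exceptional event from $\mathcal G_n$. This does not affect (9). Each remaining configuration has an associated set $A$.

Let $s=L^{2/3}$. Partition $V$ into the Voronoi cells of a maximal $s$-separated set. These cells have diameter at most $2s$ and at least $cs^D$ vertices. Let $A^*$ be the union of the cells in which $A$ has a strict majority. By (3),
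$$|A\triangle A^*|\le\sum_{\text{cells }P}\frac{2\,|P\cap A|\,|P\setminus A|}{|P|}\le Cs|\partial A|=O(L^{D-1/3}).$$
By (4), $A^*$ consists of $O(L^{D/3})$ cells, all meeting $B(o,2L^{D+1})$. So $A^*$ takes $e^{o(L^{D-1})}$ values.

Hence there is a value of $A^*$ such that the corresponding part of $\mathcal G_n$ has probability at least $e^{-(w'+o(1))L^{D-1}}$. Choose a configuration $\omega_n$ in this part, and let $A_L$ be its set. The whole part is contained in $\mathrm{Iso}(A_L,m'_L)$, for some $m'_L=o(L^D)$.

By (4) and Lemma 5, we may assume that $L^{-D}|A_L|\to v\in[1,\infty)$. Lemmas 6 and 7 and inequality (5) give
$$w\ \ge\ w'\ \ge\ \sum_jI(F_j)\ \ge\ w\sum_j|F_j|^{(D-1)/D}\ \ge\ w\,v^{(D-1)/D}\ \ge\ w.$$
So all these inequalities are equalities. Since $w>0$, we have $v=1$. By strict concavity, exactly one $F_j$ has positive volume. This set has volume $1$ and energy $w$, so it belongs to $\mathcal M$.

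The volumes converge, so the convergence to this set in Lemma 6 holds in $L^1(N)$. As $|\mathcal C^+\setminus A_L|=o(L^D)$ in the configuration $\omega_n$, we obtain $\Delta_n(\omega_n)\to0$. This proves the claim.

Taking $\mathcal G_n=\{n\le|\mathcal C|<\infty\}$ and using (6), we obtain the limit in Theorem 1 and the existence of minimisers. For $\mathcal G_n=\{n\le|\mathcal C|<\infty,\ \Delta_n\ge\varepsilon\}$, the claim shows that (9) is impossible. Therefore
$$\limsup_{n\to\infty}L^{1-D}\log\mathbb P(\mathcal G_n)<-w,$$
which is the second assertion of Theorem 1. ∎

## 6 Positivity and convexity of $\tau$

It remains to show that the positively homogeneous extension of $\tau$ is a norm.

**Symmetry.** Replacing $S$ by $Q_\ell\setminus S$ shows that $\mathcal A_\ell(\nu,\rho)\subset\mathcal A_\ell(-\nu,2\rho)$ for large $\ell$. Thus $\tau(-\nu)=\tau(\nu)$.

**Positivity.** For $0<a<1/2$, consider the slab $F=Q_\nu\cap\{|\nu\cdot z^1|<a\}$. It has volume $2a$. Its two large faces have normals $\pm\nu$ and area $1$, and its other faces have total perimeter at most $Ca$. By (5),
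$$2\tau(\nu)+Ca\ge w\,(2a)^{(D-1)/D}.$$
Since $w>0$, a small value of $a$ gives $\tau(\nu)>0$.

**Triangle inequality.** Let $\nu=a_1\nu_1+a_2\nu_2$, where $\nu,\nu_1,\nu_2$ are unit vectors of $\mathfrak m_1$, the last two are linearly independent, and $a_1,a_2>0$.

In their plane, consider the periodic staircase through $0$ whose sides have outer normals $\nu_1,\nu_2$ and lengths $\lambda a_1,\lambda a_2$, alternately. Let $F$ be the set of $z$ such that the projection of $z^1$ on this plane lies strictly on the inner side of the staircase. Its faces are pieces of vertical hyperplanes. As $\lambda\to0$, the set $F$ converges to $H_\nu$, and the total area in $\overline{Q_\nu}$ of its faces with normal $\nu_i$ tends to $a_i$.

Fix $\rho$, and then a small $\lambda$. For each face, apply Lemma 4 to a thin compact neighbourhood of the part of the face that lies in $\overline{Q_\nu}$ at distance at least $\eta$ from the other faces. Close the remaining edges of $\partial F_\ell$ touching $Q_\ell$. By Lemma 1(i), there are at most $C(\lambda)\eta\ell^{D-1}$ of them.

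By (7), these events together give a set $S$ that differs from $F_\ell$ in $O(\ell^{D-1})$ vertices and has no open boundary edge inside $Q_\ell$. So they imply $\mathcal A_\ell(\nu,\rho)$. We apply Harris' inequality, and let successively $\ell\to\infty$, $\eta\to0$, $\lambda\to0$ and $\rho\to0$. This yields
$$\tau(\nu)\le a_1\tau(\nu_1)+a_2\tau(\nu_2),$$
and completes the proof of Theorem 1. ∎

## References

[ACC] K. Alexander, J. T. Chayes, L. Chayes. The Wulff construction and asymptotics of the finite cluster distribution for two-dimensional Bernoulli percolation. *Comm. Math. Phys.* 131 (1990).

[ADS] M. Aizenman, F. Delyon, B. Souillard. Lower bounds on the cluster size distribution. *J. Stat. Phys.* 23 (1980).

[AKL] L. Ambrosio, B. Kleiner, E. Le Donne. Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane. *J. Geom. Anal.* 19 (2009).

[Am] L. Ambrosio. Some fine properties of sets of finite perimeter in Ahlfors regular metric measure spaces. *Adv. Math.* 159 (2001).

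[BB] E. Babson, I. Benjamini. Cut sets and normed cohomology with applications to percolation. *Proc. Amer. Math. Soc.* 127 (1999).

[Br] E. Breuillard. Geometry of locally compact groups of polynomial growth and shape of large balls. *Groups Geom. Dyn.* 8 (2014).

[BT] I. Benjamini, R. Tessera. First passage percolation on nilpotent Cayley graphs. *Electron. J. Probab.* 20 (2015).

[Ce1] R. Cerf. Large deviations for three dimensional supercritical percolation. *Astérisque* 267 (2000).

[Ce2] R. Cerf. *The Wulff Crystal in Ising and Percolation Models.* Lecture Notes in Math. 1878, Springer, 2006.

[CMT] D. Contreras, S. Martineau, V. Tassion. Supercritical percolation on graphs of polynomial growth. *Duke Math. J.* 173 (2024).

[CT] R. Cerf, M. Théret. Law of large numbers for the maximal flow through a domain of $\mathbb R^d$ in first passage percolation. arXiv:0907.5504.

[DERST] S. Diskin, P. Easo, R. R. Radhakrishnan, B. Sudakov, V. Tassion. Supercritical sharpness of percolation. Preprint, 2026.

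[FSS] B. Franchi, R. Serapioni, F. Serra Cassano. On the structure of finite perimeter sets in step 2 Carnot groups. *J. Geom. Anal.* 13 (2003).

[GM] G. Grimmett, J. Marstrand. The supercritical phase of percolation is well behaved. *Proc. Roy. Soc. London A* 430 (1990).

[Gr] M. Gromov. Groups of polynomial growth and expanding maps. *Publ. Math. IHÉS* 53 (1981).

[Gu] Y. Guivarc'h. Croissance polynomiale et périodes des fonctions harmoniques. *Bull. Soc. Math. France* 101 (1973).

[Ja] S. Janson. Large deviations for sums of partly dependent random variables. *Random Structures Algorithms* 24 (2004).

[KZ] H. Kesten, Y. Zhang. The probability of a large finite cluster in supercritical Bernoulli percolation. *Ann. Probab.* 18 (1990).

[LR] G. P. Leonardi, S. Rigot. Isoperimetric sets on Carnot groups. *Houston J. Math.* 29 (2003).

[Pa] P. Pansu. Croissance des boules et des géodésiques fermées dans les nilvariétés. *Ergodic Theory Dynam. Systems* 3 (1983).

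[Ti] Á. Timár. Cutsets in infinite graphs. *Combin. Probab. Comput.* 16 (2007).

[Tr] V. I. Trofimov. Graphs with polynomial growth. *Math. USSR-Sb.* 51 (1985).
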